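\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\XX}{\mathbb X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{The Secant Varieties to Segre Products of Four Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\XX\subset\PP^{N-1}$ be the Segre product of four complex projective spaces, with $N>55000$. We find the dimensions of all the secant varieties of $\XX$. Defectivity occurs only for unbalanced products and for $\PP^1\times\PP^1\times\PP^{b-1}\times\PP^{b-1}$, as Abo, Ottaviani and Peterson conjectured. The range $N\le 55000$ is the one covered by an earlier randomized computation. The proof makes points collide onto a scroll over an elliptic curve, where maximal rank follows from semistability.
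\end{abstract}

\maketitle

\section{Introduction}

In 1891 C.~Segre embedded a product $\PP(A_1)\times\cdots\times\PP(A_k)$ in $\PP(A_1\otimes\cdots\otimes A_k)$ as the variety
$$\XX=\{[v_1\otimes\cdots\otimes v_k]\mid 0\ne v_i\in A_i\}$$
of decomposable tensors. The secant variety $\sigma_r(\XX)$ is the closure of the set of sums of $r$ such tensors. Its dimension tells us whether a general tensor of rank $r$ has finitely many decompositions. The first $r$ for which it fills the space is the rank of a general tensor.

The varieties of reducible forms of a given type are finite linear projections of Segre varieties. For reducible plane curves, Catalisano, Geramita, Gimigliano and Shin \cite{CGGS} showed that the secant line variety can be defective only when one factor dominates the others. The sequel \cite{CGGHMNS} conjectured the same for all secant varieties of reducible hypersurfaces, and used the projection to obtain results on Segre varieties. For Segre varieties themselves, the corresponding prediction is the conjecture of Abo, Ottaviani and Peterson \cite{AOP}. It says that, apart from the \emph{unbalanced} products, in which one factor is very large, the only defective formats are
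$$3\times4\times4,\qquad 3\times b\times b\ \ (b\text{ odd}),\qquad 2\times2\times b\times b.$$

The first general results are due to Strassen \cite{St} and Lickteig \cite{Li}, who settled the case of three equal factors. Catalisano, Geramita and Gimigliano found the unbalanced defective cases \cite{CGG1} and dealt with products of lines \cite{CGG2}. The conjecture is proved for $r\le6$ in \cite{AOP}. Gesmundo \cite{Ge} obtained asymptotically sharp bounds, and treated $(\PP^n)^4$ for $n\le10$ up to two secant varieties. Blomenhofer and Casarotti \cite{BC} confined the possible defective values of $r$ to an interval of length about $2\dim\XX$. Such bounds leave out the values next to the expected generic rank, on which the conjecture depends. In ambient dimension at most $55000$, the conjecture was confirmed by a randomized numerical computation of Vannieuwenhoven, Vandebril and Meerbergen \cite{VVM}; see also \cite{COV}.

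Here we prove the conjecture for every product of four factors beyond that range. There is no restriction on the relative sizes of the factors, and the proof uses no computer calculation.

Section 2 translates the problem by means of Terracini's Lemma and solves its analogue for elliptic scrolls. Section 3 contains the main result (Theorem \ref{main}) and an outline of the argument, which is carried out in Section 4. Section 5 illustrates the construction, and Section 6 collects some remarks and questions.

\section{Preliminaries}

We work over $\CC$. Let $2\le a_1\le a_2\le b\le c$, and let
$$Y=\PP^{a_1-1}\times\PP^{a_2-1}\times\PP^{b-1}\subset\PP(V),\qquad \XX=Y\times\PP(C),\qquad \dim C=c.$$
We set
$$M=a_1a_2b,\qquad n=\dim Y,\qquad N=Mc,\qquad \Sigma=n+c.$$
The \emph{expected dimension} of $\sigma_r(\XX)$ is $\min\{N,r\Sigma\}-1$, and $\sigma_r(\XX)$ is \emph{defective} if its dimension is smaller.

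Write $T_P\subset V$ for the affine tangent space to $Y$ at $P$. The affine tangent space to $\XX$ at $P\otimes v$ is $T_P\otimes v+P\otimes C$, and we call $P\otimes C$ a \emph{fibre}. By Terracini's Lemma, $\dim\sigma_r(\XX)+1$ is the dimension of the span of $r$ general tangent spaces. This dimension can only drop under specialization and passage to limits.

Suppose that the vectors $v$ are taken from a basis of $C$. Then the span is a direct sum of $c$ subspaces of $V$, called \emph{slices}. A point contributes $T_P$ to its own slice and $P$ to each of the others. This is the splitting method of \cite{AOP}. We use without further comment that adding general points to a subspace raises its dimension by one each time, until the whole space is reached.

\begin{lem}\label{unb}
If $\Sigma>M$, then $\sigma_r(\XX)$ is defective exactly for $M-n<r<\min\{M,c\}$, and there its dimension is $r(M+c-r)-1$.
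\end{lem}

\begin{proof}
For $r\le c$, general vectors $v_1,\dots,v_r$ are part of a basis. Hence the span has dimension $r\min\{M,r+n\}+(c-r)\min\{M,r\}$. For $r=c$ this equals $N$.
\end{proof}

We turn to bundles on the elliptic curve $E:\ y^2=x^3+1$, whose point at infinity is denoted by $\infty$. The following facts are in \cite{At,Tu}.
\begin{itemize}
\item Tensor products of semistable bundles are semistable.
\item A semistable bundle has $H^1=0$ if its slope is positive and $H^0=0$ if its slope is negative. It is globally generated if its slope exceeds $1$.
\item Stable bundles of a given slope are parameterized by $E$, through their determinants. Semistable bundles of rank $n$ and degree $m$ have moduli space $\mathrm{Sym}^{\gcd(n,m)}E$, and a general one is a sum of distinct stable bundles.
\end{itemize}
The \emph{slopes} of a bundle are its Harder--Narasimhan slopes. We say that a bundle $\cE$ of rank $n$ is \emph{$m$-good} if a general semistable bundle of rank $n$ and degree $m$ is a subsheaf of $\cE$.

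\begin{lem}\label{good}
Let $\cE=\cE_0\oplus\cE_1$ have rank $n$, and suppose that all the slopes of $\cE_1$ exceed $m/n+1$. Then $\cE$ is $m$-good in each of the following cases:

(i) $\cE_0=\bigoplus L_i^{\oplus\nu_i}$, where the $L_i$ are distinct line bundles of the same degree $\mu$, and $\nu_i\le\mu n-m$ for all $i$;

(ii) $\cE_0$ is stable, of rank less than $n$ and slope greater than $m/n$.
\end{lem}

\begin{proof}
Let $\cF$ be general semistable of rank $n$ and degree $m$. As $\cF^\vee\otimes\cE_1$ is globally generated, it is enough to find a generically surjective map $\cF\to\cE_0$.

(i) Let $\cG$ be a stable summand of $\cF^\vee$ and let $I$ be a set of indices. The $L_i^{-1}$ are mutually orthogonal spherical objects. So the cone of the evaluation map
$$\textstyle\bigoplus_{i\in I}\Hom(L_i^{-1},\cG)\otimes L_i^{-1}\longrightarrow\cG$$
is the image of $\cG$ under a composition of spherical twists. These are autoequivalences \cite{ST}, so the cone is indecomposable. On a curve this forces the map to be injective or surjective. Hence, in the generic fibre of $\cF^\vee$, the spaces $\Hom(\cF,L_i)$, $i\in I$, span a subspace of dimension $\min\{n,|I|(\mu n-m)\}\ge\sum_I\nu_i$. By Rado's theorem we can pick $\nu_i$ maps from the $i$-th space, for every $i$, all of them generically independent.

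(ii) We argue as for quiver representations \cite{Sc}. Let $\cF\to\cE_0$ have the largest possible rank, with kernel $\mathcal K\neq0$, image $\mathcal I$ and cokernel $\mathcal Q$. Suppose that $\mathcal Q$ has positive rank. We have $\Hom(\cE_0,\mathcal I)=0$ by stability, and $\Hom(\mathcal I,\mathcal K)=0$ because $\cF$ has no nonzero nilpotent endomorphism. By Serre duality, $\Ext^1(\mathcal I,\cE_0)=\Ext^1(\mathcal K,\mathcal I)=0$. Thus $\Hom(\cF,\cE_0)\to\Hom(\mathcal K,\mathcal Q)$ is onto. The locally free part of $\mathcal Q$ has larger slope than $\mathcal K$, so it receives a nonzero map from $\mathcal K$. Adding a small multiple of a lift of this map increases the rank, a contradiction.
\end{proof}

Let $\psi:\Omega\to U$ be a holomorphic map from a connected manifold to a vector space. The \emph{tangent spaces} and \emph{fibres} of $\psi\otimes C$ are the subspaces $\mathrm{Im}\,d\psi_\omega\otimes v+\psi(\omega)\otimes C$ and $\psi(\omega)\otimes C$ of $U\otimes C$. If $\cE$ has positive slopes, its \emph{scroll} is the evaluation map $\psi_\cE$ from the total space of $\cE^\vee$ to $H^0(\cE)^*$.

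Tangency conditions on scrolls can be expressed through elementary modifications, an idea used in higher genus by Choe and Hitching \cite{CH}. In the next statement $c=\dim C$ is any positive integer.

\begin{prop}\label{scroll}
Let $\cE$ be an $m$-good bundle of rank $n$ and degree $D=m+k$, with positive slopes. Let $c\le s\le k$, and assume that $s=k$ or $k\ge n+2$. Then $s$ general tangent spaces and $k-s$ general fibres of $\psi_\cE\otimes C$ span a space of dimension $\min\{Dc,\ kc+sn\}$.
\end{prop}

\begin{proof}
The data are points $p_i\in E$ and vectors $\xi_i\in\cE_{p_i}^\vee$ for $i\le k$, together with $v_i\in C$ for $i\le s$. Let $\cF\subset\cE$ and $\cG\subset C^*\otimes\cO$ be the kernels of evaluation on the $\xi_i$ and on the $v_i$.

Near $p_i$, $i\le s$, write a section of $\cE\otimes C^*$ as a matrix, in bases which begin with $\xi_i$ and $v_i$. The section annihilates the tangent space if and only if its first row and column vanish at $p_i$ and its corner entry vanishes twice. For $i>s$ only the first row has to vanish. So the annihilator of our span is $H^0(\cF\otimes\cG)$. Since $\deg(\cF\otimes\cG)=mc-sn$, we must show that $h^0(\cF\otimes\cG)=\max\{0,mc-sn\}$.

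The Quot scheme of subsheaves of given finite colength in a bundle on $E$ is irreducible. Moreover $C^*\otimes\cO$ is $(-s)$-good by Lemma \ref{good}. Therefore each of $\cF$ and $\cG$ is a general semistable bundle, and we are done if $mc\ne sn$.

Let $mc=sn$, and suppose that $H^0(\cF\otimes\cG)\ne0$. Then $\cF$ and $\cG^\vee$ have stable summands in common. The determinant of the sum of these summands is a rational map from the space of data to a copy of $E$. It is constant on projective spaces, so it depends only on the $p_i$. It does not involve $p_{s+1},\dots,p_k$, because $\cG$ does not. It is symmetric in $p_1,\dots,p_s$, so it is a function of $\cO(p_1+\dots+p_s)=\det\cG^\vee$. Now a proper partial sum of general points of $E$ is not a function of their total sum. Thus all of $\cG^\vee$ is a summand of $\cF$.

If $s=k$, the same reasoning applied to $\cF$ gives $\cF\cong\cG^\vee$. Then $\det\cE\cong\cO(2\sum p_i)$, which is false for general points. If $s<k$, then by symmetry the sum of any $s$ of the $p_i$ is the determinant of a summand of $\cF$. So $\cF$ determines all the differences $p_i-p_j$ up to finitely many choices. This is impossible, since $\cF$ has at most $n<k-1$ moduli.
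\end{proof}

We say that $\psi$ \emph{degenerates} to $\psi'$ if $g_\eps\circ\psi\circ\varphi_\eps\to\psi'$ uniformly on some open set as $\eps\to0^+$, for suitable holomorphic maps $\varphi_\eps$ and linear isomorphisms $g_\eps$. Derivatives then converge as well. So the conclusion of Proposition \ref{scroll} holds, as a lower bound, for every map which degenerates to $\psi_\cE$.

\section{The main theorem}

We keep the notation
$$\XX=\PP^{a_1-1}\times\PP^{a_2-1}\times\PP^{b-1}\times\PP^{c-1},\qquad 2\le a_1\le a_2\le b\le c,$$
$$M=a_1a_2b,\qquad n=a_1+a_2+b-3,\qquad N=Mc,\qquad\Sigma=n+c.$$

\begin{thm}\label{main}
Let $N>55000$. Then $\sigma_r(\XX)$ has the expected dimension, except in the following cases:
\begin{itemize}
\item $M-n<r<\min\{M,c\}$, where its dimension is $r(M+c-r)-1$;
\item $a_1=a_2=2$, $b=c$ and $r=2b-1$, where its codimension is $2$.
\end{itemize}
\end{thm}

{\it Sketch of the proof.} The case $\Sigma>M$ is Lemma \ref{unb}, and all the secant dimensions for $2\times2\times b\times b$ are computed in \cite[\S4]{AOP}. In the other cases it suffices to treat $r=\lfloor N/\Sigma\rfloor$ and $r=\lceil N/\Sigma\rceil$.

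If $c$ does not divide $r$, the splitting method overloads some slices and leaves room in others. So we put only $q$ points in each slice, and let the remaining points collide along a small elliptic curve in $Y$. After rescaling they lie on an elliptic scroll. By Proposition \ref{scroll}, their tangent spaces then have a limit which is spread evenly over the slices (Lemma \ref{reduce}).

For $a_1\ge3$ the elliptic curve shrinks to a general cusp (Lemmata \ref{jets} and \ref{cusp}, Proposition \ref{partI}). For $a_1=2$ we use instead an elliptic curve in $\PP^1\times\PP^1\times\PP^3$, and sometimes two collisions are needed (Lemmata \ref{mono} and \ref{indep}, Proposition \ref{partII}). One numerical case escapes this construction. It contains the exception $2\times2\times b\times b$, and the other formats in it are handled by Lemma \ref{done}.

\medskip
The theorem also gives the generic rank and the uniqueness of decompositions.

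\begin{cor}
Suppose that $N>55000$, $\Sigma\le M$, and the format is not $2\times2\times b\times b$. Then a general tensor has rank $\lceil N/\Sigma\rceil$. For $r\le N/\Sigma-1$, a general tensor of rank $r$ has a unique decomposition into $r$ decomposable tensors.
\end{cor}

\begin{proof}
The first assertion is immediate. Massarenti and Mella \cite{MM} prove uniqueness whenever the Gauss map is nondegenerate, $(r+1)\Sigma\le N$ and $\sigma_{r+1}$ is not defective. The first condition holds because $\XX$ is smooth and not linear.
\end{proof}

\section{Proof of the main theorem}

From now on $N>55000$ and $\Sigma\le M$. We set
$$\theta=M/\Sigma\ge1,\qquad r\in\{\lfloor\theta c\rfloor,\lceil\theta c\rceil\},\qquad m=M-r,$$
so that
\begin{equation}\label{near}
|m-\theta n|<1,\qquad |mc-rn|<\Sigma.
\end{equation}
Take general points $P_1,\dots,P_r\in Y$. Let $\overline V=V/\langle P_1,\dots,P_r\rangle$, a space of dimension $m$, and let $\overline T_i$ be the image of $T_{P_i}$ in it. For $c'\ge1$ and $s\le r$, consider the statement
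$$\mathbf T(c',s):\qquad \dim\sum_{i\le s}\overline T_i\otimes v_i=\min\{mc',sn\}\quad\text{for general }v_i\in\CC^{c'}.$$
Equivalently, $s$ general tangent spaces and $r-s$ general fibres of $Y\times\PP^{c'-1}$ span a space of dimension $\min\{Mc',rc'+sn\}$. We have to prove $\mathbf T(c,r)$.

\subsection{Clusters}

The following notion describes our collisions. It is related to the weight degenerations of \cite{Dr}.

A subspace $U\subset V$ of dimension $D$ is a \emph{cluster with bundle} $\cE$ if there are holomorphic maps into the affine cone over $Y$ of the form
\begin{equation}\label{cluster}
\varphi_\eps=\sum_{\alpha=1}^D\eps^{-w_\alpha}\bigl(\psi_\alpha+o(1)\bigr)v_\alpha^\eps+o(1),\qquad w_\alpha>0,
\end{equation}
where the vectors $v^\eps_\alpha$ tend to a basis $v_\alpha$ of $U$ and $(\psi_1,\dots,\psi_D)$ degenerates to $\psi_\cE$. Here $\cE$ has rank $n$ and positive slopes, and the errors are uniform. The cluster is \emph{$m_1$-good} if $\cE$ is.

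Suppose in addition that $w_D<w_\alpha$ for all $\alpha<D$, and that $(\psi_1,\dots,\psi_{D-1})$ also degenerates to such a scroll. Multiplying $\varphi_\eps$ by a suitable power of $\eps$ shows that $U'=\langle v_1,\dots,v_{D-1}\rangle$ is a cluster. We then call $U'\subset U$ \emph{nested}.

\begin{lem}\label{reduce}
(i) Let $U$ be an $(m-qn)$-good cluster of dimension $m-qn+k$, independent of $q$ general tangent spaces of $Y$, which are themselves independent. Suppose that $c'\le s\le k\le r-qc'$, and that $s=k$ or $k\ge n+2$. Then $\mathbf T(c',s+qc')$ holds.

(ii) Let $r=s_1+s_2+qc$ with $s_i\ge c$. For $i=1,2$, let $U_i$ be a $\lceil s_in/c\rceil$-good cluster of dimension $\lceil s_i\Sigma/c\rceil$. If $c\nmid s_in$, suppose that it contains a nested $\lfloor s_in/c\rfloor$-good cluster $U_i'$. If $U_1$, $U_2$ and $q$ general tangent spaces are independent, then $\mathbf T(c,r)$ holds.
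\end{lem}

\begin{proof}
(i) Consider $s$ tangent spaces and $k-s$ fibres of $\varphi_\eps\otimes\CC^{c'}$, at general parameters. In a basis adapted to (\ref{cluster}), they are spanned by the columns of a matrix
$$\begin{pmatrix}\Delta_\eps(A+o(1))\\ o(1)\end{pmatrix},$$
where $\Delta_\eps$ is diagonal with entries tending to infinity. By Proposition \ref{scroll}, $A$ has rank at least $\min\{Dc',kc'+sn\}$. Choose that many independent columns of $A$. On their combinations the upper block dominates, so a limit of their span is a subspace of $U\otimes\CC^{c'}$ of the same dimension.

Now put $q$ further points in each slice, and leave the remaining fibres general. Each slice receives $q$ tangent spaces and $r-k-q$ other general points. Since $D+qn+r-k=M$, these span a complement of $U$. The assertion follows.

(ii) We apply the first paragraph to $U_i$ and to $U_i'$, with the same points. It shows that $s_i$ tangent spaces have a limit lying between $U_i'\otimes C$ and $U_i\otimes C$, or equal to $U_i\otimes C$ when $c\mid s_in$. In the first case the limit is $(U_i'\otimes C)\oplus(v_D\otimes C_i)$ for some $C_i\subset C$.

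We may move $C_1$ and $C_2$ independently by $GL(C)$. We take them to be coordinate subspaces which meet as little as possible, and we put $q$ further points in each slice. The numbers of vectors assigned to the slices now differ by at most one, and in each slice these vectors have maximal rank. So either every slice is independent or every slice is full.
\end{proof}

In what follows $Z=\PP^{a_1-1}\times\PP^{a_2-1}\subset\PP(V_Z)$, and $f_1,\dots,f_b$ is a basis of $\CC^b$. We call the summands of $V=\bigoplus_jV_Z\otimes f_j$ \emph{layers}, to distinguish them from slices.

\subsection{The case $a_1\ge3$}

Put $Q=a_1a_2$, $z=\dim Z$ and $\nu=z-1$, so that $n=\nu+b$. In an affine chart centred at $o\in Z$, the elements of $V_Z^*$ are polynomials $h=h_0+h_1+h_2$ of degree at most two.

Take a general cuspidal arc $\alpha(\tau)=\sum_{j\ge2}\alpha_j\tau^j$, polynomial of large degree. For $i\in\{0,2,3,\dots\}$, let $\rho_i(h)$ be the coefficient of $\tau^i$ in $h(\alpha(\tau))$. Let $\pi(h)=h_2(\alpha_3)$. The next lemma is a cuspidal analogue of interpolation on curvilinear schemes \cite{CM}.

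\begin{lem}\label{jets}
Let $W\subset V_Z^*$ be a space of polynomials vanishing at $o$.

(i) If their linear parts span a space of dimension at least $2$, and $e-1\le\dim W$, then $\rho_2,\dots,\rho_e$ are independent on $W$.

(ii) Suppose that $W$ consists of quadratic forms and contains $\langle l_1,l_2\rangle\cdot\langle l_3,l_4\rangle$, with the $l_i$ independent. If $4\le e-2\le\dim W$, then $\pi,\rho_4,\dots,\rho_e$ are independent on $W$.
\end{lem}

\begin{proof}
(i) Suppose that the first relation is $\sum_{i\le p}\lambda_i\rho_i=0$, with $\lambda_p=1$ and $p\le e$. Then $p\ge4$, and the common kernel $K\subset W$ of $\rho_2,\dots,\rho_p$ is not zero. Differentiating the relation with respect to $\alpha_j$ gives
\begin{equation}\label{der}
\sum_{i\le p}\lambda_i\,[\tau^{i-j}]\,dh(\alpha(\tau))=0\qquad(h\in K).
\end{equation}
Taking $j=p,p-1,\dots,2$ in turn, we get $dh(\alpha(\tau))=O(\tau^{p-1})$. So all the derivatives of $\rho_2,\dots,\rho_p$ with respect to $\alpha$ vanish on $K$. Hence $K$ does not depend on $\alpha$. But a polynomial killed by $\rho_2$ and $\rho_4$ for every $\alpha$ is zero.

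(ii) The functionals $\rho_4,\rho_5,\pi$ give the restriction to the plane $\Pi=\langle\alpha_2,\alpha_3\rangle$, so they are independent. Suppose that the first relation ends with $\rho_p$, $6\le p\le e$. Let $K\ne0$ be the common kernel of $\pi,\rho_4,\dots,\rho_p$. Equation (\ref{der}) still holds for $j\ge4$, so $dh(\alpha(\tau))=O(\tau^{p-3})$ for $h\in K$.

If $p\ge7$, then $dh(\alpha_3)=0$, so the derivatives of $\pi$ vanish on $K$. Thus (\ref{der}) holds for $j=3,2$ as well, and $K$ is constant. If $p=6$, then $K$ consists of the forms vanishing on $\Pi$. They are singular at the general point $\alpha_2$ of $\Pi$, hence along $\Pi$, and again $K$ is constant. In both cases $\rho_4$ forces $K=0$.
\end{proof}

Choose holomorphic coordinates $x,y,u_2,\dots,u_\nu$ at $o$ in which $\alpha(\tau)=(\tau^2,\tau^3,0)$, and put $u_1=y^2-x^3-\eps^6$. Let $\phi_i$ be the monomial $x^py^{p'}$ with $2p+3p'=i$ and $p'\le1$. Every germ has a unique expansion in the products of the $\phi_i$ with monomials in $u_1,\dots,u_\nu$.

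Denote the coefficients of $\phi_i$ and of $u_l$ by $\rho_i^\eps$ and $\pi_l^\eps$, and put $\pi_l=\pi_l^0$. We regard these functionals as vectors in $V_Z$. Then $\rho_i^0=\rho_i$, the vectors $\rho_0,\rho_2,\rho_3,\pi_2,\dots,\pi_\nu$ span the tangent space $T_oZ$, and $\pi_1\equiv\pi$ modulo $T_oZ$.

\begin{lem}\label{cusp}
Let $2\le\mu\le b$ and $e_1\ge\dots\ge e_b\ge2$, with $e_\mu\ge\max\{6,e_1-1\}$. Let $U_j$ be spanned by the $\rho_i$ with $i\le e_j$ and, if $j\le\mu$, by $\pi_1,\dots,\pi_\nu$ as well. Suppose that these generators are independent for each $j$. Then $U=\bigoplus U_j\otimes f_j$ is a cluster of dimension $\mu\nu+\sum e_j$, with bundle
$$L^{\oplus\nu}\oplus\cN\oplus L'\oplus\bigoplus_{j>\mu}\cO(e_j\infty).$$
Here $L$ and $L'$ are line bundles, $\deg L=\mu$, $\deg L'\ge e_\mu+\mu$, and the slopes of $\cN$ are at least $e_\mu-\mu/(\mu-1)$. If $e_1=e_\mu$, then $\cN$ is stable.
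\end{lem}

\begin{proof}
Choose real numbers $s_1>\dots>s_b$ and $w>e_\mu$ with $e_j<s_j<e_j+1$, in such a way that $s_j>w$ exactly for $j\le\mu$. Then $s_1<w+2$. Consider the point of $Z$ given by
$$x=\eps^2X,\qquad u_l=\eps^wt_l,\qquad y=\eps^3\sqrt{X^3+1+\eps^{w-6}t_1}.$$
Tensor it with $\sum_j\eps^{-s_j}\beta_jf_j$. The result has the form (\ref{cluster}). The functions $\psi_\alpha$ are
$$\beta_j\phi_i(p)\quad(i\le e_j),\qquad\beta_jt_l\quad(j\le\mu),$$
where $p=(X,\sqrt{X^3+1})\in E$. The first group is the scroll of $\bigoplus\cO(e_j\infty)$.

Let $L=\cO(\mu\infty)$, with basis of sections $\sigma_1,\dots,\sigma_\mu$. Multiplication by these sections defines an exact sequence
$$0\to\cN\to\bigoplus_{j\le\mu}\cO(e_j\infty)\to L'\to0,\qquad L'\supset L(e_\mu\infty).$$
The kernel $\mathcal K$ of $H^0(L)\otimes\cO\to L$ is a shifted spherical twist of $L$. It is therefore simple, hence stable, and its slope is $-\mu/(\mu-1)$. Since $\mathcal K(e_\mu\infty)\subset\cN$ with torsion quotient, and with equality when $e_1=e_\mu$, the assertions about $\cN$ follow. In particular $H^1(\cN)=0$.

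Finally, put $\beta_j=\lambda\sigma_j(p)+\eps\beta_j'$ for $j\le\mu$, with $\beta'$ in a complement of the line spanned by $\sigma(p)$, and divide the sections of $\cN$ by $\eps$. In the limit the sequence splits. The functions $\beta_jt_l$ become $\lambda t_l\sigma_j(p)$, which give $L^{\oplus\nu}$.
\end{proof}

\begin{prop}\label{partI}
If $a_1\ge3$, then $\mathbf T(c,r)$ holds.
\end{prop}

\begin{proof}
We use Lemma \ref{reduce}(i) with $c'=c$ and $s=k=r-qc$. Put $\gamma=\theta-q$ and $m_1=m-qn$. We need $\gamma\ge1$, and an $m_1$-good cluster of dimension $\gamma\Sigma$ which is independent of $q$ general tangent spaces. By (\ref{near}), $m_1\le\lceil\gamma n\rceil$.

\medskip
{\it Case 1: $\theta\le b-\nu/n$.} Take $q=0$, $\mu=b$ and $e_j=Q-\nu$ for all $j$. Lemma \ref{jets}(ii) gives $U=V$, and we have $\nu\le bn-m$.

By Lemma \ref{good}(i), with $\cE_0=L^{\oplus\nu}$, it suffices to show that
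$$Q-\theta\ge z+1+\frac1{b-1}+\frac1n.$$
Since $\Sigma\ge2b+\nu$, we have $Q-\theta\ge Q/2+Q\nu/(4b+2\nu)$. If $(a_1,a_2)\ne(3,3)$, the first term is at least $z+1$ and the second is at least $12/(b+2)$, which is enough.

If $a_1=a_2=3$, then $N\le81b^2$ gives $b\ge27$, and $m/n<9/2$. The bundle $\cN$ is stable of slope $5-1/(b-1)$, so Lemma \ref{good}(ii) applies with $\cE_0=\cN$.

\medskip
{\it Case 2: $a_1\ge4$ and $\theta>b-2/3$.} Since $\nu/n<2/3$, this completes the case $a_1\ge4$. Set
$$t=\lceil(\theta+2/3)/b\rceil\ge2,\qquad\eta=Q/\Sigma,\qquad\zeta=2/(3b),$$
so that $\eta>t-1-\zeta$.

We first record some consequences of $N>55000$. The inequality of the means gives $\Sigma\ge59$. If $b\le9$, then $\Sigma<Q/(1-\zeta)<Q+b$, so $c\le Q-z\le75$ and $N\le54675$. Thus $b\ge10$ and $\zeta\le1/15$. From $\Sigma>3a_2$ we get $a_1>3(t-16/15)$, and we also have $a_2^2\ge Q>59(t-16/15)$. Together with $a_1\ge4$, these inequalities give
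\begin{equation}\label{room}
a_1\ge2t,\qquad a_2\ge2t+3.
\end{equation}
If $a_1=4$, then $t=2$ and $\Sigma\le4a_2+2$. In that case $N\le a_2(3a_2+1)^2$, so $a_2\ge19$.

{\it Choice of the cluster.} Take $\mu=6$ if $a_1=4$ and $c\ge a_2+5$. Otherwise take $\mu=\min\{8,\lfloor b/2\rfloor\}$. Define $q$ by $q+\mu=\lceil\theta+2/3\rceil$, so that $\mu-5/3<\gamma\le\mu-2/3$. We claim that
\begin{equation}\label{size}
\gamma\Sigma\ge\mu n+b+\mu.
\end{equation}
It is enough to have $(\mu-5/3)c\ge5n/3+b+\mu$. For the first choice of $\mu$ this follows from $n\le2c-4$. For the second, the right side is at most $6b-5+\mu$. So the inequality holds if $b\ge16$, if $b=15$ and $c\ge18$, and if $b\le14$, since then $c\ge21$. The only format left is $15\times15\times15\times17$, where (\ref{size}) reads $366\ge316$.

Choose $e_1\ge\dots\ge e_b$ as equal as possible, with sum $\gamma\Sigma-\mu\nu$. By (\ref{size}), $e_\mu\ge\mu+2$ and $e_b\ge\mu+1$. We have $\nu\le\mu n-m_1$ and $m_1/n<\mu-2/3+1/n$. So the bundle of Lemma \ref{cusp} is $m_1$-good by Lemma \ref{good}(i).

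{\it An inequality.} We will need
\begin{equation}\label{load}
tz+q+e_1\le Q.
\end{equation}
Since $e_1<\gamma+\gamma c/b+1$ and $Q-\theta=\eta(\nu+c)$, it suffices to prove
\begin{equation}\label{load2}
\eta(\nu+c)-tz\ge\gamma c/b.
\end{equation}
Note that $\gamma/b\le1/2-\zeta\le\eta/2$. If $t\ge4$, then $z\le2(c-1)$ shows that the left side of (\ref{load2}) is at least $(1-3\zeta)(c-1)\ge c/2$.

For $t\le3$, write $2\eta(\nu+c)=Q+\eta(\nu+c-b)$. Then (\ref{load2}) follows from
$$Q+\eta(z-1)-2tz\ge2\gamma,$$
where $2\gamma\le44/3$. We check this case by case.
\begin{itemize}
\item If $t=3$, it is enough that $Q\ge4.07z+16.6$. This follows from $Q>113$ for $z\le23$, and from $Q\ge6(z-4)$ otherwise.
\item If $t=2$ and $a_1\ge5$, it is enough that $Q\ge3.07z+15.6$. For $z\ge16$ use $Q\ge5(z-3)$. For $z\le15$ use $Q\ge62$: indeed $Q\le61$ would give $\Sigma\le65$, $b+c\le58$ and $N\le51301$.
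\item If $a_1=4$, we need $\eta(a_2+1)\ge8+2\gamma$. For $c\ge a_2+5$ we have $2\gamma\le32/3$, $a_2\ge19$ and $\eta>55/57$. For $c\le a_2+4$ we have $a_2\ge22$ and $\eta\ge1$.
\end{itemize}

{\it Independence.} We use the specialization known for lines as a sundial \cite{HH}. Assign to each layer a group of $t-1$ or $t$ general points of $Z$, with $q+\mu$ members in total. In each of the first $\mu$ layers, one member is $o$. The other $q$ members will carry our tangent spaces. As $2\mu\le b$, we can order the layers cyclically, $j\mapsto j^+$, so that $j\le\mu$ implies $j^+>\mu$.

Lift a member $z_i\ne o$ of the $j$-th group to $z_i\otimes(f_j+\eps\lambda_if_{j^+})\in Y$, with the $\lambda_i$ distinct and nonzero. The tangent spaces to $Z$ at $v\otimes v'$ and $w\otimes w'$ meet in $\langle v\otimes w',w\otimes v'\rangle$. For every pair in the $j$-th group, subtracting the two lifts and dividing by $\eps$ produces these two vectors in layer $j^+$. This includes the pairs containing $o$, since $T_oZ\otimes f_j\subset U$ for $j\le\mu$.

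Hence the limit of the sum of $U$ and the $q$ tangent spaces contains, in layer $j$:
\begin{itemize}
\item the tangent spaces to $Z$ at the members of the $j$-th group;
\item the block $\langle v,w,\dots\rangle\otimes\langle v',w',\dots\rangle$ defined by the preceding group;
\item $U_j$ and the remaining points, which are general.
\end{itemize}
The off-diagonal parts of the blocks replace exactly what is lost in the intersections. So it is enough to show that there are no further relations. The expected dimension in a layer is at most $tz+q+e_1$, hence at most $Q$ by (\ref{load}).

By (\ref{room}), the block is independent of the sum of the tangent spaces. Let $W$ be the space of forms vanishing on both and at $o$. If $j\le\mu$, then $W$ satisfies the hypothesis of Lemma \ref{jets}(ii), because $a_1-t\ge2$ and $a_2-2t\ge2$. If $j>\mu$, the linear parts of $W$ span a space of dimension at least $a_2-2t-1\ge2$, so Lemma \ref{jets}(i) applies. Adding the general points completes the argument.

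\medskip
{\it Case 3: $a_1=3$, outside Case 1.} Here $\nu/n\le1/2$, and $\Sigma\ge3a_2+2$ would give $\theta\le b-1/2$. So $a_2=b$ and $c\in\{b,b+1\}$, with $b\ge27$.

If $c=b$, then $r=bc$. We put $b$ points in each slice, one in each layer. Every layer receives one tangent space of $Z$ and general points, so no cluster is needed.

If $c=b+1$, take $q=b-4$. Then $\gamma\Sigma=11b+4$ and $m_1/n<3.7$. Take $\mu=5$, $e_1=\dots=e_6=7$, $e_b=4$, and all the other $e_j$ equal to $6$. Lemma \ref{good}(i) applies with $\cE_0=\cO(4\infty)$.

For independence, put one point in each of the layers $6,\dots,b-1$ and two in layer $b$. Send the block of the last two to layer $6$. In layer $b$ the two tangent spaces have codimension $b-2$, and they are joined by $\rho_0,\rho_2,\rho_3,\rho_4$ and $b-6$ general points. Each other layer receives at most $2b+6$ vectors. Lemma \ref{jets} applies as before.
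\end{proof}

\subsection{The case $a_1=2$}

We write $a=a_2$, so that $n=a+b-1$ and $M=2ab$. Since $M^2\ge N>55000$ and $2c^3\ge N$, we have $ab\ge118$, $b\ge11$ and $c\ge31$.

We construct clusters of two types $\kappa\in\{2,3\}$, with $\kappa\le a$. Let $w$ be an affine coordinate on $\PP^1$. On $\PP^{a-1}$ take affine coordinates $x,u_1,\dots,u_{a-2}$ for type $2$, and $x,y,u_1,\dots,u_{a-3}$ for type $3$. Let $\beta_j$ be the coordinates on $\CC^b$, and consider the lists
$$(1,x,w,xw)\quad\text{for type }2,\qquad(1,x,y,w,xw)\quad\text{for type }3.$$
The cluster will be spanned by the basis vectors of $V$ dual to these monomials:
\begin{itemize}
\item the whole list times $\beta_j$, for the four \emph{core} layers $j\le4$;
\item the first $e_j\ge2$ members of the list times $\beta_j$, for $j>4$;
\item $u_l\beta_j$ for $j\le\mu_l$, where $2\le\mu_l\le4$.
\end{itemize}
A given number $\lambda\le b-4$ of the non-core layers are \emph{reserved}. In those we require $e_j\le\kappa$.

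\begin{lem}\label{mono}
There is a $(2n-d)$-good cluster of this form, of dimension $2n-d+k$, under the following conditions:
\begin{align}
\text{type }2:&\quad d\ge\lambda+2,\quad\max\{d+6,\,b+4,\,n+3-d\}\le k\le2n+d-2\lambda-4;\label{t2}\\
\text{type }3:&\quad d\ge2,\quad\max\{d+8,\,b+6,\,n+4-d\}\le k\le2n+d+b-2\lambda-8.\label{t3}
\end{align}
If $k$ exceeds the first term of the maximum, the cluster can be taken to contain a nested $(2n-d-1)$-good cluster.
\end{lem}

\begin{proof}
Give the members of the list the weights $(0,2,3,5)$ or $(0,2,3,4,6)$, and let $\omega$ be the last of these. For $j\le4$, give $\beta_j$ the weight $-\omega-(5-j)/5$. Choose the weight of each other $\beta_j$, and of each $u_l$, so that the last monomial listed for it has weight in $(-1/10,0)$. The chosen monomials are then exactly those of negative weight. Scaling the coordinates accordingly gives (\ref{cluster}), with these monomials as the $\psi_\alpha$.

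{\it The scroll.} Let $x,w$ be functions of degree $2$ on $E$ with simple poles, exactly one of them in common. Let $L_x\not\cong L_w$ be the bundles of their polar divisors. For type $3$, take a general $p_0\in E$ and $y\in H^0(L_x(p_0))\setminus H^0(L_x)$. Then the first $e$ members of the list form a basis of the sections of a line bundle of degree $e$.

Let $L$ be a general line bundle of degree $4$. Choose a basis $\sigma_1,\dots,\sigma_4$ of $H^0(L)$ whose first three and first two members span $H^0(L(-p_1))$ and $H^0(L(-p_1-p_2))$, with $p_1,p_2$ general. Setting $\beta_j=\sigma_j$ embeds $E$ in $\PP^1\times\PP^1\times\PP^3$, with coordinates $x,w,\beta_1,\dots,\beta_4$.

By the base point free pencil trick, the sixteen trilinear forms restrict onto $H^0(L_xL_wL)$, which has dimension $8$. By the same trick, $E$ lies on two independent forms $F_1,F_2$ in $(x,\beta)$ and on two independent forms $F_3,F_4$ in $(w,\beta)$. The equations $F_1=F_2=0$ define the graph of the ruling of the smooth quadric swept out by the secants of $|L_x|$. The same holds for $F_3,F_4$ and $|L_w|$. These two quadrics are distinct, so they meet transversally along the quartic $E$. Hence $F_1,\dots,F_4$ are normal coordinates along the curve. The kernel of the restriction is therefore
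$$\langle F_1,F_2\rangle\langle1,w\rangle\oplus\langle F_3,F_4\rangle\langle1,x\rangle.$$
Scale the $F_i$ by $\eps^2$. The sixteen functions degenerate to the scroll of $L_xL_wL\oplus L_w^{\oplus2}\oplus L_x^{\oplus2}$.

For type $3$, scale also the difference between the coordinate $y$ and its value on $E$, this time by $\eps$. If $\sigma\in H^0(L(-p_0))$, then $y\sigma$ agrees on $E$ with a form in $(x,\beta)$. The differences give a summand $L(-p_0)$. The one remaining function raises the degree of the first summand to $9$.

Each non-core layer contributes a line bundle of degree $e_j$, and each $u_l$ contributes one of degree $\mu_l$. So the summands of degree $2$ fall into the three classes $L_w$, $L_x$ and $L(-p_1-p_2)$, with multiplicities
$$2,\qquad2+\#\{j:e_j=2\},\qquad\#\{l:\mu_l=2\}.$$
All the other summands have degree at least $3$. By Lemma \ref{good}(i), the bundle is $(2n-d)$-good if these three multiplicities are at most $d$.

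{\it The count.} If all the $e_j$ and $\mu_l$ equal $2$, the dimension is $2n+2\kappa+2$. We have to increase at least $b-2-d$ of the $e_j$ and at least $a-\kappa-d$ of the $\mu_l$. For type $2$, there are enough unreserved layers because $d\ge\lambda+2$. After that we may add monomials one at a time until all the $e_j$ and $\mu_l$ are maximal. This gives the ranges (\ref{t2}) and (\ref{t3}).

Under the last hypothesis, some $e_j$ or $\mu_l$ exceeds $2$. We take the weight of its last monomial closest to zero. Removing that monomial raises one multiplicity by at most one, which gives the nested cluster.
\end{proof}

\begin{lem}\label{indep}
Suppose that $q+\kappa J\le a$ and $q+4J\le b$. Then $q$ general tangent spaces and $J$ suitably placed clusters of type $\kappa$, each with $\lambda=q+4(J-1)$ reserved layers, are independent. In particular, $q\le a$ general tangent spaces of $Y$ are independent.
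\end{lem}

\begin{proof}
Give the $q+J$ objects distinct centres $p_i\in\PP^1$ and independent subspaces $A_i\subset\CC^a$. For a point, $A_i$ is spanned by its second coordinate. For a cluster, $A_i$ corresponds to the first $\kappa$ members of the list. Give each point one layer and each cluster four core layers, all distinct. For each cluster, reserve the layers belonging to the other objects.

In a layer belonging to the $i$-th object, that object lies in $p_i\otimes\CC^a+\CC^2\otimes A_i$, and every other object lies in its own $p_{i'}\otimes A_{i'}$. In the remaining layers, the $i$-th object lies in $\CC^2\otimes A_i$. In both cases these spaces are independent.
\end{proof}

Write
$$m=gn-d,\qquad0\le d<n.$$
Since $1\le\theta<a$, (\ref{near}) gives $1\le g\le a$ and $g<\theta+1$. If $d=0$, then any $g$ of the $\overline T_i$ have direct sum $\overline V$, by Lemma \ref{indep}. Distributing the points evenly among the slices then proves $\mathbf T(c,r)$. So we assume that $d\ge1$, and hence $g\ge2$.

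\begin{lem}\label{numbers}
Let $a\ge3$.

(i) If $g=a$, then $d\ge a$.

(ii) If $c\ge n$, then $2g\le b+2$. If moreover $d\ge2$ and $g<a$, then $2g\le b+2d-4$.

(iii) If $c>n$, then $r\ge m$ and $r-(g-2)n\ge n+7$. If moreover $d=1$, then $r\ge m+6$.
\end{lem}

\begin{proof}
(i) Since $\Sigma\ge n+b$, we have
$$d>(a-\theta)n-1\ge\frac{an(a-1)}{n+b}-1>a-1.$$

(ii) Here $m\le ab\le r$, and $2ab\le b(n+1)$. So $2g\le b+(b+2d)/n<b+3$. This proves everything unless $d=2$. In that case it gives $2g\le b$ for $a\ge6$, while for $a\le5$ we have $2g\le8\le b$.

(iii) The number $r-m=2r-M$ is even, and $r-(g-2)n=2n-d+(r-m)$. So there is nothing to prove unless $r-m\le4$.

In that case $\theta c<ab+3$, that is, $(ab-3)(c-n)<6n$. Hence $c\le n+2$ and $(a-6)(b-6)<33$. If $a\ge7$, this gives $a+b\le45$ and $ab\le266$, so that $N<55000$. Thus $a\le6$ and $b\ge65$. As $m\ge ab-2$, we get $an-m\le32$. So $g=a$ and $a\le d\le32$, and the assertions follow.
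\end{proof}

\begin{lem}\label{done}
If $a\ge3$, $c>n$ and $d=1$, then $\mathbf T(c,r)$ holds.
\end{lem}

\begin{proof}
By Lemma \ref{numbers}, $g<a$, $g\le b-3$ and $r\ge gn+5$. By Lemma \ref{indep}, any $g-1$ of the $\overline T_i$ are independent, and their sum has codimension $n-1$. For a set $I$ of $g$ indices, the $\overline T_i$ span $\overline V$ with exactly one relation $\sum_{i\in I}t_{I,i}=0$.

We may assume that $(g-1)c<r<gc$, since otherwise slices suffice. Put $g$ or $g-1$ points in each slice. Consider a slice with index set $I$, $|I|=g$, and perturb its vectors $v_i$ by $\eps\lambda_i$ times the basis vector of another slice. In the limit, that slice gains the vector $t_I=\sum\lambda_it_{I,i}$. We distribute these vectors evenly among the slices with $g-1$ points. So it suffices to prove the following.

\smallskip
{\it Claim: if $|I_0|=g-1$, and $I_1,\dots,I_p$ are $g$-sets, disjoint from each other and from $I_0$, with $p\le n-1$, then general $t_{I_1},\dots,t_{I_p}$ are independent modulo $\sum_{I_0}\overline T_i$.}
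\smallskip

Take the least $p$ for which this fails. The proper subspace
$$S=\textstyle\sum_{I_0}\overline T_i+\langle t_{I_1},\dots,t_{I_{p-1}}\rangle$$
contains $t_I$ for every $g$-set $I$ disjoint from $I_0,\dots,I_{p-1}$. By symmetry, $S$ does not change if one of $I_1,\dots,I_{p-1}$ is replaced by such an $I$. There are at least $g+1$ unused indices, and the disjointness graph on the $g$-subsets of a $(2g+1)$-set is connected. So these replacements connect all the choices. Therefore $S$ contains $t_{I,i}$ whenever $I\cap I_0=\emptyset$.

Say $1,\dots,2n+1\notin I_0$, and fix a set $I'$ of $g-2$ further indices outside $I_0$. We show that the $n$ vectors $t_{I,1}$, for $I=\{1,2l\}\cup I'$ and $1\le l\le n$, span $\overline T_1$. This gives $S=\overline V$, a contradiction.

Project the last two factors from the coordinates of $P_1$, obtaining a map $\varpi:Y\dashrightarrow\PP^{a-2}\times\PP^{b-2}$. Specialize $P_{2l+1}$ to a general point of the fibre through $P_{2l}$. This fibre is a copy of $(\PP^1)^3$ through $P_1$, and its span lies in $T_{P_1}+T_{P_{2l}}$. The component of $P_{2l+1}$ in $T_{P_1}$ is a general tangent vector. We are done if, for each $I$, this remains the only relation. That is, the $r-g-1$ other points must be independent modulo $\sum_IT_{P_i}$.

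We add the other $n-1$ special pairs first, and the general points last. After $i\le n-2$ pairs, the space $W$ of forms vanishing on everything added so far has
$$\dim W=M-g(n+1)-2i\ge b.$$
If the next pair imposes only one condition, then $W=F\cdot\varpi^*W'$ for a fixed form $F$. Since $\dim W\ge b$, the space $W'$ consists of bilinear forms and $F$ is a linear form on $\PP^1$. The elements of $W'$ are singular at $g-2$ general points and vanish at $i$ more. So
$$\dim W\le(a-g+1)(b-g+1)-i.$$
Comparing the two expressions gives $(a-2)(b-2)\le(g-1)^2+1$. This is false, as $g-1\le a-2$ and $g-1\le b-4$.
\end{proof}

\begin{prop}\label{partII}
If $a_1=2$ and the format is not $2\times2\times b\times b$, then $\mathbf T(c,r)$ holds.
\end{prop}

\begin{proof}
If $a=2$, then $g=2$ and $r=2n+d-4$. The value $d=1$ would mean $r=2b-1$, while $\theta c\ge2b$ for $c>b$. So $d\ge2$, and (\ref{t2}) holds with $\lambda=0$ and $k=r$. Lemma \ref{reduce}(i) applies with $q=0$.

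Let $a\ge3$. Whenever we use a single cluster, we take $q=\lambda=g-2$, with type $2$ if $g=a$ and type $3$ if $g<a$. For type $2$ we then have $d\ge\lambda+2$, by Lemma \ref{numbers}(i). Note also that
$$g<\theta+1\le2b^2/(3b-1)+1.$$
So $g+2\le b$, and $g+5\le b$ when $b\ge25$. This gives the condition $q+4J\le b$ of Lemma \ref{indep} in all the cases below.

\medskip
{\it Case 1: $c>n$.} By Lemma \ref{done} we may assume that $d\ge2$. Let $c'\le n$, and let $s+qc'$ be either $\lfloor c'm/n\rfloor$ or $\lceil c'm/n\rceil$. Then $c'\le s\le2n-d$.

Take $k=\max\{s,n+7\}$. By Lemma \ref{numbers}, we have $k\le r-qc'$, and $k$ satisfies (\ref{t2}) or (\ref{t3}). So Lemma \ref{reduce}(i) gives $\mathbf T(c',\lfloor c'm/n\rfloor)$ and $\mathbf T(c',\lceil c'm/n\rceil)$.

Now split $C$ into summands of dimension $n$ and at most one smaller summand. For the former, $c'm/n=m$ is an integer. So the $r$ points can be distributed among the summands in such a way that either all of them are independent or all of them are full.

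\medskip
{\it Case 2: $c\le n$.} Here $N>55000$ gives $b\ge25$ and $n\ge48$. We also have $n\le2c-1$ and $m\ge ab$. Put $j=gc-r$. By (\ref{near}),
\begin{equation}\label{jd}
|jn-dc|<n+c,\qquad\text{so}\quad0\le j\le c.
\end{equation}
Let $k=2c-j$. We distinguish three possibilities.

\smallskip
{\it (a) $d\ge2$ and $k\ge\max\{d+8,b+6,n+4-d\}$.} We use one cluster, with $s=k$. Only the upper bounds for $k$ have to be checked. We have $k\le2n-d$: this is an equality if $c=n$, and it follows from (\ref{jd}) otherwise. That settles type $2$, and also type $3$ when $c=n$, by Lemma \ref{numbers}(ii).

For type $3$ with $\ell=n-c\ge1$, we have
$$2\theta\le b+\frac{b(\ell+2)}{4b-2-\ell}\le b+0.8\,\ell.$$
Hence $2g<2\theta+2(d+1)/n\le b+2\ell+d-3$. So $k\le2c\le2n+d+b-2g-4$, as required.

\smallskip
In the other two cases we apply Lemma \ref{reduce}(ii) with $s_i=2c-j_i$, where $j_1$ and $j_2$ differ by at most one. Put $\delta_i=j_in/c$. We need Lemma \ref{mono} with $\lfloor\delta_i\rfloor$ and $s_i$ in place of $d$ and $k$. Since $c\le n<2c$, we have
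$$\lceil\delta_i\rceil\le2j_i,\qquad n-\lfloor\delta_i\rfloor\le2(c-j_i),\qquad s_i\le2n-\delta_i.$$
So the required clusters, nested where necessary, exist under these conditions:
\begin{align}
\text{type }2:&\quad3\le j_i\le(2c-6)/3,\qquad\delta_i\ge\lambda+2;\label{u2}\\
\text{type }3:&\quad4\le j_i\le(2c-8)/3,\qquad2\lfloor\delta_i\rfloor\ge2\lambda+8-b.\label{u3}
\end{align}

\smallskip
{\it (b) $d=1$ or $k\le n+3-d$.} If $d=1$, then $j\le2$ by (\ref{jd}). In the other case
$$d-3+(2c-n)\le j<1+(d+1)c/n.$$
This gives $n\ge2c-4$, so $a\ge c-3$ and $c/n\le31/58$. It follows that $d\le7$ and $j\le5$. In both cases $d<a$, so $g<a$ by Lemma \ref{numbers}(i). Moreover $g\ge3$, as $m\ge ab>2n$.

Take two clusters of type $2$, with $q=g-3$, $\lambda=g+1$ and $j_1+j_2=c+j$. Then
$$(c-1)/2\le j_i\le(c+6)/2\le(2c-6)/3.$$
Since $\theta\le(n+1)^2/(3n+1)$, we have $g+3<n/3+5\le n/2-1\le\delta_i$. So (\ref{u2}) holds.

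\smallskip
{\it (c) $k\le\max\{d+7,b+5\}$.} By (\ref{jd}) and $\Sigma\ge2c$, we get $(j+1)\Sigma>(2c-9)c$. In particular $j\ge17$. This excludes $a=3$, where $d\le6$. So $a\ge4$, and $m\ge ab>3n$ gives $g\ge4$.

Take $q=g-4$, $\lambda=g$ and $j_1+j_2=j$. Then $8\le j_i\le(c+1)/2\le(2c-8)/3$, and
$$\delta_i\ge\frac{(j-1)n}{2c}>\frac{cn}{\Sigma}-5.$$

If $g\le a-2$, we use type $3$. From $cn\ge M-b$ we get $\delta_i>\theta-11/2$, so $\lfloor\delta_i\rfloor\ge g-7$. As $b\ge25$, condition (\ref{u3}) holds.

If $g\ge a-1$, we use type $2$. Now $\theta>a-2$, so $(a-1)(a-2)<4b$. If $b\le39$, this gives $a\le13$ and $N\le51714$. Thus $b\ge40$, and then $a\le0.35\,b$. Therefore
$$\delta_i>\frac{bn}{n+b}-5\ge\frac b2+\frac{a-1}5-5\ge a+2\ge\lambda+2,$$
and (\ref{u2}) holds.

In (b) and (c) we have $q+2\kappa\le a$, so Lemma \ref{indep} provides the required independence.
\end{proof}

Propositions \ref{partI} and \ref{partII} complete the proof of Theorem \ref{main}.

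\section{The Main Theorem in examples}

The table shows the construction at the generic rank for three formats. In each of them, $qc$ points are placed in slices and the remaining $s$ points collide.
$$
\begin{array}{|c|c|c|c|c|}
\hline
\text{format}&\text{generic rank}&q&s&\text{cluster}\\ \hline
16\times16\times16\times16&1075&60&115&\text{cusp, }\mu=8\\
2\times32\times32\times32&690&20&50&\text{type }3,\ d=28\\
2\times3\times100\times100&298&1&198&\text{type }2,\ d=4\\ \hline
\end{array}
$$

The exception $2\times2\times b\times b$ is visible in the bundles. For $r=2b-1$ we have $d=1$, so a semistable bundle of rank $n$ and degree $2n-1$ has only one map, up to scalars, to each line bundle of degree $2$. The bundle of Lemma \ref{mono} contains two copies of $L_w$, and so it is not $(2n-1)$-good.

\section{Further Remarks and Questions}

The hypothesis $N>55000$ is used only in the numerical inequalities. For the finitely many smaller formats with $\Sigma\le M$, the classification rests on \cite{VVM}, whose certificate is probabilistic. We have not given an independent proof for them.

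Products with a different number of factors are not treated here. For three factors the method meets a real obstacle. In that case any two tangent spaces of $Y$ intersect, so $Y$ cannot degenerate to an elliptic scroll whose slopes all exceed $2$.

We end with three questions.

$a)$ Can collisions along elliptic curves be used for the higher secant varieties of the varieties of reducible forms studied in \cite{CGGS,CGGHMNS}?

$b)$ When $\Sigma$ divides $N$, do the scrolls give useful bounds for the number of decompositions of a general tensor?

$c)$ Does Theorem \ref{main} hold in positive characteristic? Our proof of Lemma \ref{jets} uses that a subspace with zero derivative is constant.

\end{document}
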